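\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal E}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\vol}{vol}

\title{The Schoen--Marques--Neves conjecture in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Schoen and Marques--Neves in every dimension $n+1\ge4$: in a closed manifold of positive Ricci curvature, the first Betti number of a closed two-sided embedded minimal hypersurface is at most a constant times its Morse index. The area is bounded by a sublinear power of the index. With no curvature assumption, the first Betti number is bounded linearly by index plus area. For $4\le n+1\le6$ the same holds for all Betti numbers and for the total curvature. In $\R^4$, $\R^5$ and $\R^6$, the index of a complete embedded minimal hypersurface of finite total curvature is comparable to its total curvature.
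\end{abstract}

\maketitle

\section{Introduction}

Let $M^n\subset X^{n+1}$ be a smooth embedded minimal hypersurface. We write $A$ for its second fundamental form, $|M|$ for its area, and $\Ind(M)$ for its Morse index, computed on sections of the normal bundle.

Schoen and Marques--Neves conjectured that if $X$ is closed and has positive Ricci curvature, then
\begin{equation}\label{conj}
b_1(M;\R)\le C_X\Ind(M)
\end{equation}
for all closed $M$; see \cite[\S8]{Ne}, \cite[\S4.1]{Ma} and \cite{ACS}. Here and below, $C_X$ denotes a constant depending only on the Riemannian manifold $X$, and $C_n$ one depending only on $n$. Stable hypersurfaces, which in this setting are one-sided, must be excluded from \eqref{conj}.\footnote{Minimizing area in the nonzero class of $H_2(L(4,1);\mathbb Z_2)$ gives a stable surface with $b_1>0$. Products with round spheres give examples in higher dimensions.}

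\subsection*{Previous results}
The harmonic form method of Ros \cite{Ros} proves \eqref{conj} for special ambient metrics. These include round spheres (Savo \cite{Sa}), rank one symmetric spaces (Ambrozio--Carlotto--Sharp \cite{ACS}), and the spaces treated in \cite{GMR,KK}. In Euclidean space the method bounds $b_1$ and the number of ends by the index (C.~Li \cite{Li}, Chodosh--Gianocca \cite{CG}, J.~Li \cite{JLi}). Chodosh and Gianocca used it to characterize the catenoid by its index.

For general metrics and $n+1\le7$, Song \cite{So} bounded the sum of the Betti numbers by $C(1+\Ind(M))$, with $C$ depending on an upper bound for $|M|$. This quantified results of Chodosh--Ketover--M\'aximo \cite{CKM} and Buzano--Sharp \cite{BS}.

For $n=2$, Caniato \cite{Ca} recently proved \eqref{conj} for orientable two-sided surfaces. He also proved Song's conjecture that $b_1\le C_X(\Ind(M)+|M|)$ in any closed three-manifold. His proof uses Riemann--Roch and Gauss--Bonnet, and he asks for the analogous bound on all Betti numbers when $3\le n\le6$. For $n\ge3$, M\'aximo--Reiser--Semola \cite{MRS} showed that the constant in \eqref{conj} cannot depend on $n$ alone.

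\subsection*{New results}

\begin{mainthm}\label{A}
Let $X^{n+1}$ be closed with $\Ric>0$ and $n\ge3$. Every closed embedded minimal hypersurface $M\subset X$ satisfies
\[
b_1(M;\R)\le C_n\Ind(M)+C_X,\qquad |M|\le C_X\,(1+\Ind(M))^{\alpha_n},
\]
where $\alpha_n=\frac1{n-1}$ for $n\le5$ and $\alpha_n=\frac{5}{3(n+1)}$ for $n\ge6$. In particular, \eqref{conj} holds for every unstable $M$, and hence for every two-sided $M$.
\end{mainthm}

The slope depends only on the dimension. By \cite{MRS}, the additive constant must depend on $X$.

\begin{mainthm}\label{B}
Let $X^{n+1}$ be any closed Riemannian manifold with $n\ge3$. Every closed embedded minimal hypersurface $M\subset X$ satisfies
\[
b_1(M;\R)\le C_n\Ind(M)+C_X|M|.
\]
If $n\le5$, then for every field $\mathbb F$,
\[
\sum_{j=0}^n b_j(M;\mathbb F)+\int_M|A|^n\le C_n\Ind(M)+C_X|M|.
\]
\end{mainthm}

\begin{mainthm}\label{C}
Let $3\le n\le5$. Every complete connected embedded minimal hypersurface $M\subset\R^{n+1}$ of finite total curvature satisfies
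\[
C_n^{-1}\int_M|A|^n\le\Ind(M)\le C_n\int_M|A|^n .
\]
\end{mainthm}

In Theorem \ref{C} the upper bound for the index is classical \cite{BB}, and the lower bound is new. We note two consequences.
\begin{itemize}
\item If $\Ric>0$ and $4\le n+1\le7$, then closed embedded minimal hypersurfaces of bounded index have finitely many diffeomorphism types. Indeed, Theorem \ref{A} removes the area hypothesis from \cite{CKM,BS}.
\item For a bumpy metric with $4\le n+1\le 6$, min-max theory gives hypersurfaces of index $k$ and area $O(k^{1/(n+1)})$ \cite{Zh,MN}. By Theorem \ref{B}, their total Betti number is $O(k)$.
\end{itemize}
Theorem \ref{B} answers Caniato's question for $n=3,4,5$. We do not bound the higher Betti numbers when $n=6$, and we do not claim that $\alpha_n$ is optimal.

\subsection*{Method}
All three theorems follow from one inequality, Theorem \ref{master}. For every $\theta<1$ there is a function $W\ge0$ on $M$ such that, for all $f$,
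\[
\theta\int|A|^2f^2\le\int|\nabla f|^2+(C_{X,\theta}+W)f^2,
\qquad\text{and}\qquad \int W^{n/2}\le C_{n,\theta}\Ind(M).
\]
So $M$ is almost stable, up to a potential whose critical norm is controlled by the index. The point is that the area does not appear.

The main difficulty is that a ball may contain arbitrarily many sheets of $M$ while contributing only one to the index. In Section \ref{s:gap} we construct a function $\rho$ that measures the gap between sheets. Where $\rho$ is small compared with the curvature scale, it is almost a supersolution of the Jacobi equation. Where $\rho$ is bounded below, the area is bounded.

In Section \ref{s:radius} we count unstable balls across all scales. In Section \ref{s:master} we combine the two, using a spectral decomposition in place of curvature estimates. This is why the argument works in every dimension.

That nearby sheets produce Jacobi fields is classical. Our $\rho$ is a modification of the two-point function of Andrews \cite{And} and Brendle \cite{Br1,Br2}. The stability radius, the tree counting, and the idea of separating sheeted from unsheeted regions come from Song \cite{So}. We also use the computation of Schoen--Simon--Yau \cite{SSY} and the Bochner argument familiar from \cite{CSZ}.

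\section{Preliminaries}\label{s:prelim}

Let $n\ge3$. We treat two settings together.
\begin{enumerate}
\item[(i)] $X$ and $M$ are closed.
\item[(ii)] $X=\R^{n+1}$, and $M$ is complete, connected and of finite total curvature. Then $M$ is proper and regular at infinity \cite{An,Sc}. In particular $A$ and $\nabla A$ are bounded, and $M$ has Euclidean volume growth.
\end{enumerate}
Balls $B(x,r)$ are open balls of $X$. Integrals, $\nabla$ and $\Delta$ refer to $M$. Test functions are Lipschitz with compact support. We write $\nu$ for a local unit normal, $\Ric_\nu=\Ric_X(\nu,\nu)$, $I=\Ind(M)$, and
\[
v=(1+|A|^2)^{1/2},\qquad q(f)=\int|\nabla f|^2-|A|^2f^2,\qquad \En(f)=\int|\nabla f|^2+v^2f^2 .
\]
If $\sum\chi_j^2=1$, then
\begin{equation}\label{IMS}
\sum_j q(\chi_jf)=q(f)+\int\sum_j|\nabla\chi_j|^2f^2,
\end{equation}
and the same identity holds for $\En$.

\subsection*{Normalization}
Let $x,y\in X$ be close, and set $Z=\exp_x^{-1}y$ and $d=|Z|$. Identify $T_yX$ with $T_xX$ by parallel transport. Move $x$ and $y$ along geodesics with unit velocities $e$ and $e'$, and let $Z',Z''$ be the covariant derivatives of $Z$ at time zero. Then
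\begin{equation}\label{twopoint}
\begin{gathered}
(d\exp_x)_Z=\mathrm{Id}+O(d^2),\qquad Z'=e'-e+O(d^2),\qquad Z''=O(d),\\
\ip{Z'',Z}\le-\Rm(e,Z,Z,e)+O(d^3+d^2|e'-e|).
\end{gathered}
\end{equation}
The first two estimates follow from the Jacobi equation. The vector $Z''$ is smooth in $(x,Z,e,e')$, and normal coordinates show that it vanishes when $Z=0$. This gives the third estimate and reduces the fourth to the case $e'=e$. In that case the second variation of energy along a parallel field gives
\[
\ip{Z'',Z}+|Z'|^2=\tfrac12(d^2)''\le-\Rm(e,Z,Z,e)+O(d^3).
\]

In setting (i), we multiply the metric by a large constant depending only on $X$, so that the following hold.
\begin{itemize}
\item The injectivity radius exceeds $10$, and $|\Rm|+|\nabla\Rm|\le1$.
\item In normal coordinates on balls of radius $10$, the metric is $C^2$-close to Euclidean.
\item The estimates \eqref{twopoint} hold for $d\le1$, with implied constants at most $1$.
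\item $X$ has a Nash embedding with second fundamental form of norm at most $1$.
\end{itemize}
From now on, \emph{$C$ and the constants in $O(\cdot)$ depend only on $n$}. Any further dependence is shown by a subscript.

\subsection*{Standard inequalities}
The Gauss equation and minimality give
\begin{equation}\label{gauss}
\Ric_M\ge-\tfrac{n-1}{n}|A|^2-C.
\end{equation}
Simons' identity and the refined Kato inequality \cite{SSY} give, for each $k\in[0,2/n)$,
\begin{equation}\label{simons}
v\Delta v\ge k|\nabla v|^2-|A|^2v^2-C_kv^2 .
\end{equation}

\begin{lemma}[cf.\ \cite{SSY}]\label{SSY}
Let $(\gamma-1)^2<2/n$ and $w=v^\gamma$. There is $\theta=\theta(n,\gamma)<1$ with the following property. If $U\ge1$ and $\theta\int|A|^2f^2\le\int|\nabla f|^2+Uf^2$ for all test functions $f$, then for all test functions $\phi$,
\[
\int(|\nabla w|^2+v^2w^2)\phi^2\le C_\gamma\int w^2(|\nabla\phi|^2+U\phi^2).
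\]
\end{lemma}

\begin{proof}
Choose $k<2/n$ and $\theta<1$ with $\gamma^2<\theta(k+2\gamma-1)$. By \eqref{simons},
\[
w\Delta w\ge\tfrac{k+\gamma-1}{\gamma}|\nabla w|^2-\gamma|A|^2w^2-C_\gamma w^2 .
\]
Integrating against $\phi^2$ gives
\[
\tfrac{k+2\gamma-1}{\gamma}\int|\nabla w|^2\phi^2\le\gamma\int|A|^2w^2\phi^2+2\int w|\phi||\nabla w||\nabla\phi|+C_\gamma\int w^2\phi^2 .
\]
Apply the hypothesis with $f=w\phi$. Since $\gamma/\theta<(k+2\gamma-1)/\gamma$, Young's inequality gives the bound for $\int|\nabla w|^2\phi^2$. The hypothesis then gives the bound for $\int v^2w^2\phi^2$.
\end{proof}

We also use the Cwikel--Lieb--Rozenblum inequality for bundles \cite{LY,BB}. Consider a rank $m$ bundle over $M$ with a metric connection, and a bounded function $U\ge0$. In setting (i), if all sections $\xi$ in a linear space $\mathcal V$ satisfy $\int|\nabla\xi|^2\le\int U|\xi|^2$, then
\begin{equation}\label{CLR}
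\dim\mathcal V\le Cm\int(1+U)^{n/2}.
\end{equation}
The constant depends only on $n$ and on the constant in the Sobolev inequality $\|f\|^2_{2n/(n-2)}\le C\int|\nabla f|^2+f^2$. The latter is dimensional, by Michael--Simon \cite{MS} and our normalization. In setting (ii), \eqref{CLR} holds for compactly supported sections with $U$ in place of $1+U$.

\section{The gap function}\label{s:gap}

\begin{proposition}\label{gap}
For each $\eps\in(0,\frac12]$ there are $\delta=\delta(n,\eps)\in(0,\frac14)$ and a locally semiconcave function $\rho$ on $M$, with $0<\rho\le\delta/v$, such that the following hold.
\begin{enumerate}
\item[(a)] For $x\in X$ and $0<t\le r\le1$, we have $|\{\rho\ge t\}\cap B(x,r)|\le Cr^{n+1}/t$.
\item[(b)] On the open set $G=\{\rho v<\delta\}$, almost everywhere and in the sense of distributions,
\begin{equation}\label{super}
-\Delta\log\rho\ge(1-\eps)|\nabla\log\rho|^2+|A|^2+\Ric_\nu-\eps v^2 .
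\end{equation}
\end{enumerate}
\end{proposition}

The usual inscribed radius measures the largest round ball that touches $M$ at a given point. We flatten this ball slightly near the pole opposite the point of contact. This produces the favorable sign of $|A|^2$ in \eqref{super}.

\begin{proof}
\emph{Definition of $\rho$.} Let $\beta=\eps/8$. We will choose $\tau_0\in(0,\frac14)$ small depending on $(n,\eps)$, and then $\delta$ small depending on $(n,\eps,\tau_0)$. Fix a smooth function $F$ on $[0,\infty)$ with
\[
F(\sigma)=1+\sigma\ \text{ for }\sigma\ge\tau_0^2,\qquad F'=\beta\ \text{ on }[0,\tau_0^2/4],\qquad \beta\le F'\le1,\qquad|\sigma F''|\le2 .
\]
Then $1+\sigma\le F(\sigma)\le2(1+\sigma)$.

For $x,y\in M$ at distance $d\in(0,1)$ in $X$, let $Z=\exp_x^{-1}y$ and $h=|\ip{Z,\nu(x)}|$. Let $Z^\top$ be the part of $Z$ tangent to $M$. If $h\ne0$, set
\[
P(x,y)=h\,F\big(|Z^\top|^2/h^2\big).
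\]
For all other pairs set $P=\infty$. Where $P$ is finite,
\begin{equation}\label{Pcomp}
h\le d\le d^2/h\le P\le2d^2/h .
\end{equation}
Define
\[
\rho(x)=\min\Big\{\frac{\delta}{v(x)},\ \inf_{y\in M}P(x,y)\Big\}.
\]

Since $M$ is embedded, $h\le(\frac12|A(x_0)|+o(1))d^2$ as $x,y\to x_0$ in $X$. Hence $P\ge1/v(x)$ near the diagonal. For $x$ in a compact set, the pairs with $P(x,y)\le2\delta/v(x)$ therefore form a compact subset of the region where $P$ is smooth. It follows that $\rho>0$, and that the infimum is attained when $x\in G$. It also follows that $\rho$ has smooth upper support functions with locally uniform $C^2$ bounds, so $\rho$ is locally semiconcave.

\smallskip
\emph{Proof of (a).} If $\rho(x)\ge t$, then \eqref{Pcomp} gives $h\le2d^2/t$ for all $y\in M$ with $d<1$. Let $B'$ be a ball of radius $ct$, with $c=c(n)$ small. In normal coordinates, any chord joining points $x,y\in\{\rho\ge t\}\cap B'$ makes an angle at most $1/10$ with $T_xM$.

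Divide $\{\rho\ge t\}\cap B'$ into $C$ subsets, on each of which the normal line is within angle $1/10$ of a fixed line. Each subset lies in a $1$-Lipschitz graph. Thus $|\{\rho\ge t\}\cap B'|\le Ct^n$. Since $B(x,r)$ is covered by $C(r/t)^{n+1}$ such balls, (a) follows.

\smallskip
\emph{Proof of (b): setup.} Let $x_0\in G$ and $\rho(x_0)=P(x_0,y_0)$. We will find a smooth local map $x\mapsto y(x)\in M$ with $y(x_0)=y_0$ such that $P(x):=P(x,y(x))$ satisfies
\begin{equation}\label{goal}
\frac{\Delta P}{P}+|A|^2+\Ric_\nu\le\eps\big(v^2+|\nabla\log P|^2\big)\quad\text{at }x_0 .
\end{equation}
Since $P$ touches $\rho$ from above, this proves \eqref{super} wherever $\rho$ is twice differentiable, which is almost everywhere. The singular part of the Laplacian of a semiconcave function is nonpositive, so the distributional inequality follows as well.

Choose $\nu$ and an orthonormal basis $e_1,\dots,e_n$ of $T_{x_0}M$ so that $Z=h(\tau e_1+\nu)$ with $\tau\ge0$. The gradient of $\log P$ in the variable $Z\in T_{x_0}X$ is
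\begin{equation}\label{gradZ}
h^{-1}\big(\mu e_1+(1-\tau\mu)\nu\big),\qquad\text{where }\mu=2\tau F'(\tau^2)/F(\tau^2).
\end{equation}
Its orthogonal complement has the orthonormal basis
\[
e_1^*=\frac{(1-\tau\mu)e_1-\mu\nu}{\sqrt{(1-\tau\mu)^2+\mu^2}},\qquad e_i^*=e_i\quad(i\ge2).
\]
Because $y_0$ is a minimizer, $d\exp_{x_0}$ maps this complement onto $T_{y_0}M$. So $T_{y_0}M$ has an orthonormal basis $e_i'=e_i^*+O(d^2)$.

Define $y(x)$ by identifying the normal coordinates of $M$ given by $(e_i)$ at $x_0$ and by $(e_i')$ at $y_0$. Regard $Z=\exp_x^{-1}y(x)$ as a section of $TX$ along $M$, with covariant derivatives $Z_i$. The mean curvature vanishes at both $x_0$ and $y_0$. Hence $\Delta Z$ is the sum over $i$ of the vectors $Z''$ associated with $(e_i,e_i')$. By \eqref{twopoint}, at $x_0$,
\begin{equation}\label{Zder}
\begin{gathered}
Z_i=e_i^*-e_i+O(d^2),\qquad\Delta Z=O(d),\\
\ip{\Delta Z,Z}\le-\sum_i\Rm(e_i,Z,Z,e_i)+O(d^3+d^2|e_1^*-e_1|).
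\end{gathered}
\end{equation}
Use the convention $\nabla_i\nu=-Ae_i$. The Codazzi equation gives $\Div A=O(1)$, so $h=\ip{Z,\nu}$ satisfies
\begin{equation}\label{hder}
\begin{aligned}
h_i&=\ip{Z_i,\nu}-\ip{Z,Ae_i},\\
\Delta h&=\ip{\Delta Z,\nu}-2\sum_i\ip{Z_i,Ae_i}-|A|^2h+O(\tau h).
\end{aligned}
\end{equation}
Recall also that $hv\le dv\le Pv<\delta$ at $x_0$.

\smallskip
\emph{Case 1: $\tau\ge\tau_0$.} Here $P=|Z|^2/h$ to second order at $x_0$. Put $b=\tau/\sqrt{1+\tau^2}\ge\tau_0/2$. Then $\mu=2\tau/(1+\tau^2)$ and $e_1^*-e_1=-2bZ/d$. Since $v/h=Pv/d^2<\delta/d^2$, equations \eqref{Zder} and \eqref{hder} give
\[
\frac{\nabla|Z|^2}{|Z|^2}=\frac{-4be_1+O(\delta)}{d},\qquad
\frac{\Delta|Z|^2}{|Z|^2}=\frac{8b^2+O(\delta)}{d^2},
\]
\[
\frac{\nabla h}{h}=\frac{-2be_1+O(\delta)}{d},\qquad
\frac{\Delta h}{h}=\frac{O(\delta)}{d^2}.
\]
Therefore
\[
|\nabla\log P|^2=\frac{4b^2+O(\delta)}{d^2},\qquad
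\Delta\log P=\frac{8b^2-16b^2+4b^2+O(\delta)}{d^2}.
\]
Adding these gives $\Delta P/P=O(\delta)/d^2$. Also $v^2\le\delta^2/d^2$. So \eqref{goal} holds once $\delta$ is small compared with $\eps\tau_0^2$.

\smallskip
\emph{Case 2: $\tau<\tau_0$.} Now $d\le2h$, $1\le F\le2$ and $\beta\tau\le\mu\le2\tau$. By \eqref{Zder},
\[
Z_i^\top=O(\tau^2+h^2),\qquad\ip{Z_i,\nu}=O(\tau+h^2),\qquad
\ip{\Delta Z,\nu}\le-h\Ric_\nu+Ch(\tau+h).
\]
Put $D=(v^2+\tau^2/h^2)^{1/2}$. Then \eqref{hder} gives
\begin{equation}\label{hest}
\frac{|\nabla h|}{h}\le CD,\qquad\frac{|\Delta h|}{h}\le CD^2,\qquad
\frac{\Delta h}{h}\le-|A|^2-\Ric_\nu+C(\tau+h)D^2 .
\end{equation}

Let $V=Z^\top/h$ and $\sigma=|V|^2$, so that $|V|=\tau$ at $x_0$. For the connection of $M$,
\[
\nabla_iZ^\top=Z_i^\top+hAe_i,\qquad
\Delta Z^\top=(\Delta Z)^\top+\sum_i\ip{Z_i,\nu}Ae_i+A\nabla h+h\Div A .
\]
In particular $\Delta Z^\top=O(hD^2)$. With \eqref{hest}, these identities give
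\[
|\nabla V|\le|A|+C(\tau+h)D,\qquad\Delta V+2\nabla_{\nabla\log h}V=O(D^2).
\]
Hence $\Delta\sigma+2\ip{\nabla\log h,\nabla\sigma}=2|\nabla V|^2+O(\tau D^2)$. Since $P=hF(\sigma)$ and $|\nabla\sigma|^2\le4\sigma|\nabla V|^2$,
\begin{align*}
\frac{\Delta P}{P}&=\frac{\Delta h}{h}+\frac{F'}{F}\big(\Delta\sigma+2\ip{\nabla\log h,\nabla\sigma}\big)+\frac{F''}{F}|\nabla\sigma|^2\\
&\le-|A|^2-\Ric_\nu+(4F'+8\sigma|F''|)|A|^2+C(\tau+h)D^2 .
\end{align*}
If $\tau\le\tau_0/2$, then $4F'+8\sigma|F''|=4\beta$. Otherwise this coefficient is at most $20$, and $|A|^2\le\delta^2/h^2\le4\delta^2\tau_0^{-2}D^2$. In both cases,
\begin{equation}\label{case2}
\frac{\Delta P}{P}+|A|^2+\Ric_\nu\le\frac\eps2v^2+C(\tau_0+\delta+\delta^2\tau_0^{-2})D^2 .
\end{equation}

It remains to bound $D$. View $\log P$ as a function of $(Z,\nu)$. By \eqref{gradZ} and \eqref{Zder}, the variation of $Z$ contributes $-\mu e_1/h+O(h)$ to $\nabla\log P$. The variation of $\nu$ fixes $|Z|$ and changes $h$ at rate $O(\tau h|A|)$, so it contributes $O(\tau|A|)$. Thus $|\nabla\log P|\ge\beta\tau/h-Cv$, and
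\[
D^2\le C\beta^{-2}(v^2+|\nabla\log P|^2).
\]
Choosing $\tau_0$ and then $\delta$ small, \eqref{case2} implies \eqref{goal}.
\end{proof}

Test \eqref{super} with $f^2$ and use
$2f\ip{\nabla f,\nabla\log\rho}\le(1-\eps)f^2|\nabla\log\rho|^2+(1-\eps)^{-1}|\nabla f|^2$.
This shows that $G$ is almost stable:
\begin{equation}\label{thin}
q(f)\ge-2\eps\En(f)-C\int f^2\qquad\text{whenever }\operatorname{supp}f\subset G .
\end{equation}

\section{The stability radius}\label{s:radius}

Call an open set $O\subset X$ \emph{stable} if $q(f)\ge\int\Ric_\nu f^2$ for all test functions supported in $M\cap O$. Balls of radius at most $10$ are simply connected, so $M$ is two-sided in each of them. Consequently, a family of disjoint unstable open sets, each contained in such a ball, has at most $I$ members.

Following \cite{So}, define
\[
R(x)=\sup\{r\le1:B(x,r)\text{ is stable}\},\qquad x\in X .
\]
The function $R$ is $1$-Lipschitz, and $B(x,R(x))$ is stable. Since $A$ is bounded, $R$ has a positive lower bound, which depends on $M$.

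Given $S\subset X$, a \emph{net} of $S$ is a maximal family of points $x_j\in S$ for which the balls $B(x_j,r_j/10)$ are disjoint, where $r_j=R(x_j)$. By the Lipschitz property, the balls $B(x_j,r_j/2)$ cover $S$, and the balls $B(x_j,3r_j/4)$ have overlap at most $C$.

A net of $X$ therefore gives a partition $\sum\chi_j^2=1$ subordinate to stable balls, with $\sum|\nabla\chi_j|^2\le CR^{-2}$. By \eqref{IMS},
\begin{equation}\label{crude}
q(f)\ge-C\int R^{-2}f^2\qquad\text{for all test functions }f .
\end{equation}

We now improve \eqref{crude} in long stable annuli. Given $L\ge100$, call $x\in X$ a \emph{neck point} if $r=R(x)<1/(2L)$ and there is $z$ with $d(x,z)\le3r$ such that
\[
B(z,r/L)\text{ is unstable}\qquad\text{and}\qquad B(z,Lr)\setminus\overline B(z,r/L)\text{ is stable}.
\]
Let $E$ be the set of points of $X$ that are \emph{not} neck points.

\begin{lemma}\label{neck}
For each $\eps>0$ there is $L=L(n,\eps)$ such that, for all test functions $f$,
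\begin{align}
q(f)&\ge-\eps\int R^{-2}f^2-C\int f^2-C\int_ER^{-2}f^2,\label{neckq}\\
\frac15\int R^{-2}f^2&\le\int|\nabla f|^2+C\int f^2+\int_ER^{-2}f^2 .\label{hardy}
\end{align}
\end{lemma}

\begin{proof}
Let $H$ be large and $L=100e^{2H}$. For $k\in\mathbb Z$, consider the open set $\{|\log R-kH|<H\}\subset X$. Suppose that a component $O$ of this set contains a neck point $x$. Let $r,z$ be as in the definition, and put $t=d(\cdot,z)$. The definition gives
\[
|R-t|\le r/L\qquad\text{on }\{t\le Lr/2\}.
\]
On $O$ we have $e^{-2H}r<R<e^{2H}r$. Hence $O$ does not meet $\{t=Lr/2\}$, and by connectedness $O\subset\{t<Lr/2\}$. It follows that $|R-t|\le R/100$ and $t>r/L$ on $O$. So $O$ lies in the stable annulus.

By minimality and Hessian comparison, $\Delta\log t\ge(n-2)t^{-2}-C\ge t^{-2}-C$ on $M\cap O$. Test this with $f^2$, where $f$ is supported in $O$. We get $\frac14\int t^{-2}f^2\le\int|\nabla f|^2+C\int f^2$. Thus, for such $f$,
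\begin{equation}\label{oncomp}
q(f)\ge-C\int f^2,\qquad 0.24\int R^{-2}f^2\le\int|\nabla f|^2+C\int f^2 .
\end{equation}

Now take functions $\chi_k$ on $\R$, compactly supported in $(kH-H,kH+H)$, with $\sum\chi_k^2=1$ and $\sum(\chi_k')^2\le CH^{-2}$. Split each $\chi_k(\log R)f$ according to the components above. On components that contain a neck point, use \eqref{oncomp}. The other components lie in $E$; there we use \eqref{crude} for \eqref{neckq}, and no estimate is needed for \eqref{hardy}. The localization error is at most $CH^{-2}\int R^{-2}f^2$, so both inequalities follow when $H$ is large.
\end{proof}

\begin{lemma}\label{count}
Any net of $E_0=E\cap\{R<1/(2L)\}$ has at most $C_LI$ points.
\end{lemma}

\begin{proof}
Let $K=100L^2$. Say that distinct indices $i,j$ \emph{conflict} if
\[
K^{-1}\le r_i/r_j\le K\qquad\text{and}\qquad d(x_i,x_j)\le K\max(r_i,r_j).
\]
By volume comparison, each index conflicts with at most $C_L$ others. So the net splits into $C_L$ classes without conflicts. It suffices to show that any finite family without conflicts has at most $2I$ members.

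In such a family, define the \emph{parent} of $i$ to be an index $j$ of smallest radius among those with $r_j>Kr_i$ and $d(x_i,x_j)<3Lr_j$, if there is one. This defines a forest. Put $B_i=B(x_i,2Lr_i)$. Summing a geometric series, we see that
\begin{equation}\label{desc}
B_i\subset B(x_k,6Lr_k)\qquad\text{if $i=k$ or $i$ is a descendant of $k$}.
\end{equation}

We claim that if $i\ne j$, $r_i\le r_j$ and $B_i\cap B_j\ne\emptyset$, then $i$ is a descendant of $j$. Since $i$ and $j$ do not conflict, $r_i<r_j/K$. Among $i$ and its ancestors, let $k$ be the last with $r_k<r_j/K$. By \eqref{desc}, $d(x_k,x_j)<3Lr_j$. Hence $k$ has a parent $j'$, and $r_j/K\le r_{j'}\le r_j$. Also $d(x_j,x_{j'})<6Lr_j$. As there are no conflicts, $j'=j$. This proves the claim.

To each $j$ with at most one child we now assign an unstable open set $O_j\subset B_j$ that misses $B_i$ for every descendant $i$ of $j$. If $j$ has no child, take $O_j=B(x_j,2r_j)$.

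Suppose that $j$ has exactly one child $k$. By \eqref{desc}, the ball $B'=B(x_k,r_j/L)$ contains $B_i$ for all descendants $i$ of $j$. In particular $B'$ is unstable. If $d(x_k,x_j)>3r_j$, take $O_j=B(x_j,2r_j)$ again. Otherwise take $O_j=B(x_k,Lr_j)\setminus\overline{B'}$. This set is unstable because $x_j$ is not a neck point.

By the claim, the sets $O_j$ are pairwise disjoint, so there are at most $I$ of them. In a finite forest, at least half of the vertices have at most one child. The lemma follows.
\end{proof}

\section{Almost stability}\label{s:master}

\begin{theorem}\label{master}
In either setting of Section \ref{s:prelim}, with the normalization made there, let $0<\theta<1$. There is a bounded measurable function $W\ge0$ on $M$ such that
\[
\theta\int|A|^2f^2\le\int|\nabla f|^2+(C_\theta+W)f^2
\]
for all test functions $f$, and
\[
\int W^{n/2}\le C_\theta I .
\]
If $X$ is closed and $3\le p\le n$, then also
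\[
\int W^{p/2}\le C_\theta\, I^{\frac{p+1}{n+1}}\vol(X)^{\frac{n-p}{n+1}} .
\]
\end{theorem}

In high dimensions there is no pointwise bound for $Rv$. The following estimate replaces it.

\begin{lemma}\label{rellich}
For every $u$ in the $L^2$ domain of $\Delta$,
\[
\int R^2\big(v^2|\nabla u|^2+v^4u^2+|\nabla v|^2u^2\big)\le C\int R^2(\Delta u)^2+C\En(u).
\]
\end{lemma}

\begin{proof}
Since $M$ is complete, we may assume by density that $u\in C_c^\infty(M)$. Write $Y=\int|\nabla u|^2+R|\nabla u||\nabla^2u|$. Integrating the Bochner formula against $R^2$ and using \eqref{gauss} gives
\[
\int R^2|\nabla^2u|^2\le\int R^2(\Delta u)^2+\frac{n-1}{n}\int R^2|A|^2|\nabla u|^2+CY .
\]
Inequality \eqref{crude} with $f=R|\nabla u|$ gives
\[
\int R^2|A|^2|\nabla u|^2\le\int R^2|\nabla^2u|^2+CY .
\]
Since $\frac{n-1}{n}<1$, these two estimates and Young's inequality yield
\[
\int R^2v^2|\nabla u|^2\le C\int R^2(\Delta u)^2+C\int|\nabla u|^2 .
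\]
By \eqref{crude}, Lemma \ref{SSY} applies with $\gamma=1$ and $U=CR^{-2}$. Taking $\phi=Ru$, we get
\[
\int R^2(|\nabla v|^2+v^4)u^2\le C\int R^2v^2|\nabla u|^2+C\int v^2u^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{master}]
Fix a small $\eps>0$. Take $\delta,\rho,G$ from Proposition \ref{gap}, and $L,E$ from Lemma \ref{neck}. Set
\[
\lambda_j=\eps^{-2j},\qquad N=\lceil\eps^{-2}\rceil,\qquad\Lambda=\lambda_{N+1}^{1/2},\qquad T=\eps^{-1/2},
\]
and define functions on $M$ by
\[
s=\log\frac{\Lambda\rho}{\delta R}+3T,\qquad\eta=\min\{1,e^{2s/5}\},\qquad W_0=R^{-2}\eta^2\,\mathbf 1_E .
\]
The exponent $2/5$ lies between $1/3$ and $1/2$. Step 1 uses the lower bound and Step 2 uses the upper bound. We will prove that
\begin{equation}\label{main}
q(f)\ge-C\eps\,\En(f)-C\int(1+W_0)f^2
\end{equation}
for all test functions $f$, with $C$ independent of $\eps$.

\smallskip
\emph{Step 1: \eqref{main} implies the theorem.} Outside $E_0$ we have $W_0\le4L^2$. Choose $\eps=\eps(n,\theta)$ small. Then \eqref{main} gives the asserted inequality with $W=CW_0\mathbf 1_{E_0}$.

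Let $\{x_j\}$ be a net of $E_0$. On $B(x_j,r_j/2)$, the function $R$ is comparable to $r_j$, and $\eta\le C_\eps\min\{1,\rho/r_j\}^{2/5}$. For $p\ge3$ we have $\eta^p\le\eta^3$, so Proposition \ref{gap}(a) gives
\begin{align*}
\int_{B(x_j,r_j/2)}\eta^p&\le C_\eps\sum_{k\ge0}2^{-6k/5}\,\big|\{\rho\ge2^{-k}r_j\}\cap B(x_j,r_j)\big|\\
&\le C_\eps r_j^n\sum_{k\ge0}2^{-k/5}.
\end{align*}
Hence $\int W^{p/2}\le C_\eps\sum_jr_j^{n-p}$. By Lemma \ref{count}, this sum has at most $C_\eps I$ terms, which settles the case $p=n$. If $X$ is closed, then $\sum r_j^{n+1}\le C\vol(X)$, and H\"older's inequality settles the other cases.

\smallskip
\emph{Step 2: \eqref{main} holds if $f$ is supported in $\{Rv\le\Lambda\}$.} For such $f$ we have $\operatorname{supp}f\cap\{s\le2T\}\subset G$. Put
\[
J=\int_{\{s\le T\}}|\nabla\log\rho|^2f^2,\qquad m=\int R^{-2}\eta^2f^2 .
\]
Let $\zeta=\zeta(s)$ equal $1$ for $s\le T$, vanish for $s\ge2T$, and be linear in between. Since $\zeta'\le0$ and $|\nabla\log R|\le R^{-1}$,
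\[
\ip{\nabla\zeta,\nabla\log\rho}
=\zeta'\big(|\nabla\log\rho|^2-\ip{\nabla\log R,\nabla\log\rho}\big)
\le T^{-1}R^{-1}\eta\,|\nabla\log\rho| .
\]
Testing \eqref{super} with $\zeta^2f^2$ therefore gives
\[
\frac12\int\zeta^2f^2|\nabla\log\rho|^2\le C\int f^2+2\int\zeta|f||\nabla\log\rho|\big(|\nabla f|+T^{-1}R^{-1}\eta|f|\big).
\]
By Young's inequality,
\begin{equation}\label{J}
J\le C\En(f)+C\eps m .
\end{equation}

Next,
\[
|\nabla(\eta f)|\le\tfrac25R^{-1}\eta|f|+|\nabla f|+\mathbf 1_{\{s\le0\}}|\nabla\log\rho||f| .
\]
Apply \eqref{hardy} to $\eta f$. Since $(2/5)^2<1/5$, we can absorb the first term, and we obtain $m\le C\En(f)+CJ+C\int W_0f^2$. For small $\eps$, this and \eqref{J} give
\begin{equation}\label{mJ}
m+J\le C\En(f)+C\int W_0f^2 .
\end{equation}

Let $\vartheta=\vartheta(s)$ vanish for $s\le0$, equal $\pi/2$ for $s\ge T$, and be linear in between. Use \eqref{IMS} with the partition $\cos^2\vartheta+\sin^2\vartheta=1$. The localization error is
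\[
\int|\nabla\vartheta|^2f^2\le C\eps(J+m).
\]
The function $f\cos\vartheta$ is supported in $G$, so \eqref{thin} gives
\[
q(f\cos\vartheta)\ge-2\eps\En(f)-C\eps(J+m)-C\int f^2 .
\]
Since $\sin\vartheta\le\eta$, inequality \eqref{neckq} gives
\[
q(f\sin\vartheta)\ge-\eps m-C\int(1+W_0)f^2 .
\]
These three estimates and \eqref{mJ} prove \eqref{main} for $f$.

\smallskip
\emph{Step 3: \eqref{main} holds for all $f$.} The operator $-R^2\Delta$ is self-adjoint on $L^2(M,R^{-2}d\mathrm{vol})$, with quadratic form $\int|\nabla f|^2$. For $1\le j\le N$, write $f=f_1+f_2+f_3$ using its spectral projections onto
\[
[0,\lambda_j],\qquad(\lambda_j,\lambda_{j+1}],\qquad(\lambda_{j+1},\infty).
\]
By the pigeonhole principle we can choose $j$ so that $\int|\nabla f_2|^2\le\eps^2\En(f)$. The spectral theorem gives
\begin{equation}\label{spec}
\begin{gathered}
\int R^2(\Delta f_1)^2\le\lambda_j\En(f),\\
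\int R^{-2}(f_2+f_3)^2\le\eps^2\En(f),\qquad
\int R^{-2}f_3^2\le\lambda_{j+1}^{-1}\En(f).
\end{gathered}
\end{equation}
By \eqref{crude}, $\En(u)\le C\int|\nabla u|^2+R^{-2}u^2$ for all $u\in H^1(M)$. Hence $\En(f_2)\le C\eps^2\En(f)$ and $\En(f_3)\le C\En(f)$. The triangle inequality then gives $\En(f_1)\le C\En(f)$. By Lemma \ref{rellich},
\begin{equation}\label{low}
\int R^2\big(v^2|\nabla f_1|^2+v^4f_1^2+|\nabla v|^2f_1^2\big)\le C\lambda_j\En(f).
\end{equation}

The bilinear form of $q$ satisfies $|q(u,u')|^2\le\En(u)\En(u')$. So removing $f_2$ changes $q(f)$ by at most $C\eps\En(f)$. Since $\int\ip{\nabla f_1,\nabla f_3}=0$, estimates \eqref{spec} and \eqref{low} give
\[
|q(f_1,f_3)|\le\Big(\int R^2v^4f_1^2\Big)^{1/2}\Big(\int R^{-2}f_3^2\Big)^{1/2}\le C\eps\En(f).
\]
Also $q(f_3)\ge-C\eps^2\En(f)$, by \eqref{crude} and \eqref{spec}. Therefore
\[
q(f)\ge q(f_1)-C\eps\En(f).
\]

Let $\chi$ be the function of $Rv$ that equals $1$ for $Rv\le\Lambda/2$, vanishes for $Rv\ge\Lambda$, and is linear in between. Then $1-\chi\le2Rv/\Lambda$ and $|\nabla\chi|\le2\Lambda^{-1}(R|\nabla v|+v)$. By \eqref{low},
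\[
\En\big((1-\chi)f_1\big)\le C\Lambda^{-2}\lambda_j\En(f)\le C\eps^2\En(f).
\]
Thus $q(f)\ge q(\chi f_1)-C\eps\En(f)$ and $\En(\chi f_1)\le C\En(f)$.

Step 2 applies to $\chi f_1$, as we see by approximating $f_1$ in $H^1$ by test functions. Finally, since $1+W_0\le2R^{-2}$, estimate \eqref{spec} gives
\[
\int(1+W_0)(\chi f_1)^2\le2\int(1+W_0)f^2+4\eps^2\En(f).
\]
This proves \eqref{main}.
\end{proof}

\section{Proofs of the main theorems}

We keep the normalization of Section \ref{s:prelim}. Undoing it multiplies areas by a constant depending on $X$. It does not change the index, the Betti numbers or $\int|A|^n$.

Set $p=n$ if $n\le5$, and $p=4$ if $n\ge6$. In each case $\gamma=(p-2)/2$ satisfies $(\gamma-1)^2<2/n$. Fix $\theta=\theta(n)\in(\frac{n-1}{n},1)$ large enough for Lemma \ref{SSY}, and let $W$ be given by Theorem \ref{master}. Lemma \ref{SSY} gives
\[
\int v^p\phi^2\le C\int v^{p-2}\big(|\nabla\phi|^2+(1+W)\phi^2\big).
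\]
By Young's inequality, for test functions with $0\le\phi\le1$,
\begin{equation}\label{Lp}
\int v^p\phi^2\le C\int v^{p-2}|\nabla\phi|^2+C\int\phi^2+C\int W^{p/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\omega$ be a harmonic $1$-form on $M$. By the Bochner formula and \eqref{gauss},
\[
\int|\nabla\omega|^2\le\frac{n-1}{n}\int|A|^2|\omega|^2+C\int|\omega|^2 .
\]
Apply Theorem \ref{master} to $f=|\omega|$. Since $\theta>\frac{n-1}{n}$, we obtain
\[
\int|\nabla\omega|^2\le C\int(1+W)|\omega|^2 .
\]
The function $W$ does not depend on $\omega$. So Hodge theory and \eqref{CLR} give
\[
b_1(M;\R)\le C\int(1+W)^{n/2}\le C(|M|+I).
\]

If $n\le5$, then \eqref{Lp} with $\phi=1$ gives $\int v^n\le C(|M|+I)$. Under the Nash embedding of $X$, the second fundamental form $\mathrm{II}$ of $M$ satisfies $|\mathrm{II}|\le Cv$. We apply the Chern--Lashof argument \cite{CL}. For a standard Gaussian vector $\xi$, the height function $\ip{\xi,\cdot}$ is almost surely Morse on $M$. Its expected number of critical points is
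\[
(2\pi)^{-n/2}\int_M\mathbb E\,|\det\ip{\mathrm{II},\xi}|\le C\int v^n .
\]
The Morse inequalities now give $\sum_jb_j(M;\mathbb F)\le C(|M|+I)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Choose $\kappa\in(0,1]$ with $\Ric_X\ge\kappa$. Apply Proposition \ref{gap} afresh with $\eps=\kappa/2$, and let $u=\rho^{-(p-2)}$. This function is semiconvex, and $p-2\ge1$.

Almost everywhere on $G$, inequality \eqref{super} gives $-\Delta\log\rho\ge\kappa/2$. Hence $\Delta u\ge\kappa u/2$ there. At each point of $M\setminus G$, the function $u$ touches $(v/\delta)^{p-2}$ from above. By \eqref{simons}, it follows that $\Delta u\ge-C_Xv^p$ and $u\le C_Xv^p$ almost everywhere on $M\setminus G$. Thus
\[
\Delta u\ge\frac\kappa2u-C_Xv^p\qquad\text{almost everywhere on }M .
\]
The singular part of $\Delta u$ is nonnegative, so we may integrate this inequality over $M$. Using \eqref{Lp} with $\phi=1$ and Theorem \ref{master}, we get
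\begin{equation}\label{negmoment}
\int\rho^{-(p-2)}\le C_X\int v^p\le C_X\big(|M|+I^{\frac{p+1}{n+1}}\big).
\end{equation}

Cover $X$ by finitely many unit balls. By Proposition \ref{gap}(a) and the bound $\rho<1$, there is a constant $a=a(X)$ with $|\{\rho\ge t\}|\le a/t$ for all $t>0$. So $\rho<2a/|M|$ on a set of area at least $|M|/2$. With \eqref{negmoment}, this gives
\[
|M|^{p-1}\le C_X\big(|M|+I^{\frac{p+1}{n+1}}\big).
\]
Since $p-1\ge2$ and $\alpha_n=\frac{p+1}{(p-1)(n+1)}$, we conclude that $|M|\le C_X(1+I)^{\alpha_n}$.

Insert this into Theorem \ref{B}. As $\alpha_n<1$,
\[
b_1(M;\R)\le C_nI+C_X(1+I)^{\alpha_n}\le(C_n+1)I+C_X' .
\]
Finally, if $M$ is two-sided, then the constant function $1$ has negative second variation, so $I\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The upper bound for the index is \eqref{CLR}. For the lower bound, apply \eqref{Lp} to the dilate $\lambda M$, which has the same index, and scale back. With $v_\lambda=(\lambda^2+|A|^2)^{1/2}$, this gives
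\[
\int v_\lambda^n\phi^2\le C\int v_\lambda^{n-2}|\nabla\phi|^2+C\lambda^n\int\phi^2+CI .
\]
Letting $\lambda\to0$, we obtain
\[
\int|A|^n\phi^2\le C\int|A|^{n-2}|\nabla\phi|^2+CI .
\]
Take $\phi$ equal to $1$ on $B(0,r)$ and supported in $B(0,2r)$, with $|\nabla\phi|\le2/r$. By Euclidean volume growth, $\int|\nabla\phi|^n$ stays bounded as $r\to\infty$. Also $\int_{M\setminus B(0,r)}|A|^n\to0$. By H\"older's inequality, the first term on the right tends to zero. Hence $\int|A|^n\le CI$.
\end{proof}

\end{document}
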